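\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\def\Z{{\bf Z}}\def\Q{{\bf Q}}\def\R{{\bf R}}\def\C{{\bf C}}\def\F{{\bf F}}
\def\SO{{\rm SO}}\def\PSL{{\rm PSL}}\def\GL{{\rm GL}}\def\Vol{{\rm Vol}}
\def\head#1{\par\medskip\noindent{\bf #1}\quad}

\title{Galois conjugation and geometric boundaries of hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the invariant trace field of a hyperbolic 3--manifold which bounds geometrically is stable under complex conjugation. It follows that only finitely many surgeries on a hyperbolic knot are even commensurable with a geometric boundary. We also show that in every dimension $4m-1$ the $\eta$--invariants of closed hyperbolic manifolds are dense modulo $1$.
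\end{abstract}

\maketitle

\section{Introduction}

By Rohlin's theorem, topology never prevents a closed orientable 3--manifold from being a boundary. Long and Reid \cite{LR} discovered that geometry can: if $M$ is the totally geodesic boundary of a compact orientable hyperbolic 4--manifold, then $\eta(M)\in\Z$. Combined with the density theorem of Meyerhoff and Neumann \cite{MN}, this excludes infinitely many surgeries on any hyperbolic knot.

This paper concerns three questions which that argument leaves open. The first is whether the failure to bound can persist in every finite cover. The second is whether all but finitely many surgeries fail to bound. The third, raised at the end of \cite{LR}, is what happens in higher dimensions.

We fix some terminology. Hyperbolic manifolds are connected, \emph{orientable}, complete and of finite volume. A hyperbolic 3--manifold $M$ \emph{bounds geometrically} if it is the totally geodesic boundary of a hyperbolic 4--manifold; either manifold may have cusps. It \emph{virtually bounds} if some manifold commensurable with it bounds geometrically. We write $\rho\colon\pi_1M\to\PSL(2,\C)$ for the holonomy and $\bar\rho$ for its complex conjugate. The invariant trace field $kM=\Q({\rm tr}^2\rho(\gamma):\gamma\in\pi_1M)\subset\C$ is a non-real number field depending only on the commensurability class \cite{MR}. Every representation $\alpha\colon\pi_1M\to\PSL(2,\C)$ has a volume $\Vol(\alpha)\in\R$, whose definition is recalled in \S2.

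Our obstruction is the following.

\begin{theorem}\label{main}
If a hyperbolic 3--manifold $M$ bounds geometrically, then
\begin{equation}\label{vol}
\Vol(\sigma\circ\rho)+\Vol(\sigma\circ\bar\rho)=0
\end{equation}
for every field automorphism $\sigma$ of $\C$. Consequently, if $M$ virtually bounds, then $kM$ is stable under complex conjugation.
\end{theorem}

Such a field is quadratic over a real subfield. The Weeks manifold has a cubic invariant trace field. That of the Meyerhoff manifold is quartic of discriminant $-283$, and so has no quadratic subfield (see \cite{MR}). Hence:

\begin{corollary}
A hyperbolic 3--manifold whose invariant trace field has odd degree does not virtually bound. No finite cover of the Weeks manifold or of the Meyerhoff manifold bounds geometrically.
\end{corollary}

To our knowledge, these are the first commensurability classes shown to contain no geometric boundary. The closest earlier result is due to Kolpakov, Reid and Riolo \cite{KRR}, who used the cusp shape to show that a \emph{one--cusped} manifold with invariant trace field of odd degree does not itself bound geometrically.

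The condition of Theorem \ref{main} is very restrictive for Dehn fillings:

\begin{theorem}\label{fill}
Let $N$ be a hyperbolic 3--manifold with $d\geq1$ chosen cusps, and let $M$ be obtained by filling these along sufficiently long slopes. If $kM$ is stable under complex conjugation, then the lengths of the $d$ core geodesics are linearly dependent over $\Q$.
\end{theorem}

Taking $d=1$ answers the second question:

\begin{corollary}\label{knot}
Only finitely many Dehn fillings of a one--cusped hyperbolic 3--manifold virtually bound.
\end{corollary}

By the theorem of J\o rgensen and Thurston \cite{Th}, a sequence of distinct hyperbolic 3--manifolds of bounded volume has a subsequence obtained from a single manifold by filling a fixed set of cusps along slopes tending to infinity. We therefore also have:

\begin{corollary}\label{bounded}
Fix $v,\epsilon>0$. With finitely many exceptions, a hyperbolic 3--manifold of volume at most $v$ which virtually bounds contains two or more disjoint simple closed geodesics, each shorter than $\epsilon$, whose lengths are linearly dependent over $\Q$.
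\end{corollary}

Long and Reid observe that $\eta$ obstructs bounding in every dimension $4m-1$, but that no counterpart of \cite{MN} was available for $m>1$. We supply one modulo $\Z$, which is all that the obstruction needs.

\begin{theorem}\label{dense}
For every $m\geq1$, the $\eta$--invariants of closed arithmetic hyperbolic $(4m-1)$--manifolds are dense in $\R/\Z$.
\end{theorem}

\begin{corollary}\label{high}
For every $m\geq1$ there are infinitely many closed hyperbolic $(4m-1)$--manifolds which are not the totally geodesic boundary of a compact hyperbolic $4m$--manifold.
\end{corollary}

Allowing non-orientable manifolds, Chen \cite{Ch} has found closed hyperbolic manifolds which bound no compact manifold at all, in every dimension $n\geq4$ \emph{not} of the form $4m-1$. Orientable hyperbolic manifolds with non-zero torsion Pontryagin classes were constructed, by a method different from ours, in \cite{BRR}.

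In dimension $7$, the idea behind Theorem \ref{main} again excludes entire commensurability classes.

\begin{theorem}\label{triality}
No arithmetic hyperbolic 7--manifold of trialitarian type is the totally geodesic boundary of a compact hyperbolic 8--manifold.
\end{theorem}

\section{Proofs}

Our first tool is Goncharov's cocycle for the Borel class, in the form given to it by Bucher, Burger and Iozzi. For complete flags $F_0,\dots,F_3$ in $\C^n$, choose vectors $v_i^j\in F_i^j\setminus F_i^{j-1}$ and set
$$B_n(F_0,\dots,F_3)=\sum_{0\leq j_0,\dots,j_3<n}{\rm vol}\,(v_0^{j_0+1},\dots,v_3^{j_3+1}).$$
In each term the four vectors are taken modulo $F_0^{j_0}+\dots+F_3^{j_3}$. If they are then all non-zero and span a plane, the term is the signed volume of the ideal tetrahedron they define. Otherwise it is zero.

The function $B_n$ is a bounded, $\GL(n,\C)$--invariant cocycle on the set of all flags \cite{BBI}. Evaluating it on the orbit of any one flag gives a class $\beta_n\in H^3_b(\PSL(n,\C);\R)$, where we regard the group as discrete.

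If the components of a subcomplex $A\subset X$ have amenable fundamental groups, then $H^3_b(X,A)\to H^3_b(X)$ is an isomorphism \cite{Gr}. A class in $H_b^3(\pi_1M)$ can therefore be evaluated on $[M_0,\partial M_0]$, where $M_0$ is $M$ with its cusps truncated. The value of $\alpha^*\beta_2$ is $\Vol(\alpha)$. In particular $\Vol(\rho)=\Vol(M)=-\Vol(\bar\rho)$. We use volume rigidity in the following form.

\begin{theorem}[See \cite{BBI}, Theorem 1]\label{rigid}
If $|\Vol(\alpha)|=\Vol(M)$, then $\alpha$ is conjugate in $\PSL(2,\C)$ to $\rho$ or to $\bar\rho$.
\end{theorem}

\head{Proof of Theorem \ref{main}}
Let $M=\partial W$. The spin representation gives a homomorphism $\SO_0(4,1)\to\PSL(4,\C)$. In a suitable basis, its restriction to $\SO_0(3,1)=\PSL(2,\C)$ is $A\mapsto{\rm diag}(A,\bar A)$. Compose the holonomy of $W$ with this homomorphism and apply $\sigma$ to the matrix entries. We obtain a representation $\theta\colon\pi_1W\to\PSL(4,\C)$ whose restriction to $\pi_1M$ is block diagonal, with blocks $\sigma\rho$ and $\sigma\bar\rho$.

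Block diagonal matrices preserve the set of flags
$$\lambda\oplus0\ \subset\ \C^2\oplus0\ \subset\ \C^2\oplus\lambda',$$
where $\lambda,\lambda'$ are lines. Consider a non-zero term of $B_4$ on four such flags. If every $j_i\leq1$, the vectors lie in $\C^2\oplus0$, and they can span a plane in the quotient only if every $j_i=0$. If some $j_i\geq2$, then $\C^2\oplus0$ is killed. The vectors are then non-zero only if every $j_i\geq2$, and they can span a plane only if every $j_i=2$. Thus on these flags
$$B_4=B_2(\lambda_0,\dots,\lambda_3)+B_2(\lambda'_0,\dots,\lambda'_3),$$
and $\theta^*\beta_4$ restricts on $M$ to $(\sigma\rho)^*\beta_2+(\sigma\bar\rho)^*\beta_2$.

Truncating the cusps of $W$ gives a compact manifold $W_0$ with boundary $M_0\cup A$. Here $M_0\cap A=\partial M_0$, and $A$ consists of compact flat manifolds with possibly empty geodesic boundary, so its fundamental groups are virtually abelian. Hence $\theta^*\beta_4$ lifts to $H^3_b(W_0,A)$. Since $[M_0,\partial M_0]$ maps to zero in $H_3(W_0,A)$, equation (\ref{vol}) follows.

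Now let $\sigma$ fix $kM$ pointwise. The irreducible representations $\sigma\rho$ and $\rho$ have the same $\PSL(2,\C)$--character, so they are conjugate, and $\Vol(\sigma\rho)=\Vol(M)$. By (\ref{vol}), $\Vol(\sigma\bar\rho)=-\Vol(M)$. Theorem \ref{rigid} shows that $\sigma\bar\rho$ is conjugate to $\bar\rho$, so $\sigma$ fixes $\overline{kM}$ pointwise. As this holds for all such $\sigma$, we get $\overline{kM}\subset kM$, and the two fields are equal. The assertion about virtual bounding follows from commensurability invariance of $kM$. \qed

\head{Heights of Dehn fillings}
To prove Theorem \ref{fill} we compare upper and lower bounds for heights. This strategy is due to Bombieri, Masser and Zannier \cite{BMZ}, and methods of this kind were brought to Dehn filling by Jeon \cite{J,J2}. Let $h$ be the absolute logarithmic Weil height. The lower bounds are as follows.

\begin{theorem}\label{lehmer}
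{\rm(a) (Amoroso--David \cite{AD})} For each $s$ there are $c,\kappa>0$ such that multiplicatively independent elements $\alpha_1,\dots,\alpha_s$ of a number field of degree $D$ satisfy $h(\alpha_1)\cdots h(\alpha_s)\geq cD^{-1}(\log3D)^{-\kappa}$.

{\rm(b) (A weak form of Amoroso--Zannier \cite{AZ})} There is $c>0$ such that $h(\alpha)\geq c\,[\Q^{ab}(\alpha):\Q^{ab}]^{-2}$ for every non-zero algebraic $\alpha$ which is not a root of unity.
\end{theorem}

We recall the deformation theory of \cite{Th,NZ}. The structures on $N$ near the complete one which remain complete at the unchosen cusps are parametrized by the logarithmic holonomies $u_1,\dots,u_d$ of the meridians. The logarithmic holonomies $v_i$ of the longitudes are holomorphic in $u$. At $u=0$ we have $v_i=0$ and $dv_i=\tau_i\,du_i$, where $\tau_i\notin\R$.

Put $x_i=e^{u_i}$ and $y_i=e^{v_i}$. The character of the structure, together with the $x_i$ and $y_i$, traces out a smooth branch of a $d$--dimensional variety. Normalizing gives an affine variety $Y$ over a number field, on which the squared traces and the $x_i^{\pm1},y_i^{\pm1}$ are regular functions. The $u_i$ are coordinates on a neighbourhood $U\subset Y$ of the complete structure. We use primes for the corresponding functions on the complex conjugate variety $\overline Y$, so that $dv_i'=\bar\tau_i\,du_i'$ at the base point.

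Shrink $U$ so that the following hold for all real pairs $(\alpha_i,\beta_i)$ with $\max(|\alpha_i|,|\beta_i|)=1$, and for all $J\subset\{1,\dots,d\}$.
\begin{itemize}
\item[(i)] The $d$ functions $\alpha_iu_i+\beta_iv_i$ have independent differentials on $U$.
\item[(ii)] The $2d$ functions $u_j-u_j'$, $v_j-v_j'$ (for $j\in J$) and $\alpha_ju_j+\beta_jv_j$, $\alpha_ju_j'+\beta_jv_j'$ (for $j\notin J$) have independent differentials on $U\times\overline U$.
\end{itemize}
This is possible because both hold at the base point, as $\tau_i\notin\R$, and the pairs range over a compact set.

Let $M$ be the filling along slopes $(p_i,q_i)$, and put $n_i=\max(|p_i|,|q_i|)$. When all the $n_i$ are large, $M$ corresponds to a point $z\in U$ with $p_iu_i+q_iv_i=2\pi\sqrt{-1}$. By (i), $z$ is an isolated solution on $Y$ of the equations $x_i^{p_i}y_i^{q_i}=1$. Its Galois conjugates over a field of definition of $Y$ are isolated solutions too, so B\'ezout's theorem gives
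\begin{equation}\label{degree}
[kM:\Q]\leq Cn_1\cdots n_d .
\end{equation}
Here and below, $C$ denotes various constants independent of the filling. At $z$ we have $(x_i,y_i)=(t_i^{-q_i},t_i^{p_i})$, where $t_i$ is the holonomy of the $i$th core. The length of this core is $|\log|t_i||$, and $t_i+t_i^{-1}\in kM$.

The upper bound we need is Jeon's \cite{J}. For completeness we give a proof, using the method of Habegger \cite{Ha}.

\begin{lemma}\label{height}
We have $h(t_i)\leq C/n_i$.
\end{lemma}

\begin{proof}
It suffices to bound
$$H(z)=\sum\big(h(x_i)+h(y_i)\big)=\sum(|p_i|+|q_i|)h(t_i).$$
Suppose that $H(z_\nu)\to\infty$ along a sequence of fillings. Passing to a subsequence, assume that $(p_i,q_i)/n_i\to(\alpha_i,\beta_i)$. Assume also that the $z_\nu$ lie in an irreducible subvariety $Z\subset Y$ over $\overline\Q$, no proper closed subset of which contains infinitely many of them. Then $e=\dim Z\geq1$. By (i), after renumbering, the functions $\alpha_iu_i+\beta_iv_i$ with $i\leq e$ are local coordinates on $Z$ at some smooth point in $U$.

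For a large integer $T$, choose integers $a_i,b_i$ within $1$ of $T\alpha_i,T\beta_i$, and let
$$\psi=(x_i^{a_i}y_i^{b_i})_{i\leq e}\colon Z\to(\C^*)^e .$$
The constants $c_j>0$ which follow do not depend on $T$. The functions $(a_iu_i+b_iv_i)/T$ converge to the local coordinates just chosen. Hence $(a_iu_i+b_iv_i)_{i\leq e}$ maps an open subset of $Z$ biholomorphically onto a ball of radius $c_1T$. Counting the points of a coset of $(2\pi\sqrt{-1}\,\Z)^e$ in this ball gives $\deg\psi\geq c_2T^e$.

Take a projective model of $Z$ on which $(x_i,y_i)_{i\leq d}$ and $\psi$ extend to morphisms to products of projective lines. Let $A$ and $B$ be the respective pull-backs of $\mathcal O(1,\dots,1)$. These are nef, $B^e\geq c_2T^e$, and $A\cdot B^{e-1}\leq c_3T^{e-1}$ by B\'ezout's theorem. Siu's criterion (\cite{La}, Theorem 2.2.15) states that $B-\lambda A$ is big for rational $\lambda>0$ with $B^e>e\lambda A\cdot B^{e-1}$. So a multiple of $B-c_4TA$ is effective, and the associated height is bounded below off a proper closed subset. For large $\nu$ this yields
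$$\sum_{i\leq e}h(\psi_i(z_\nu))\geq c_4T\,H(z_\nu)-O_T(1).$$
On the other hand $\psi_i(z_\nu)=t_i^{b_ip_i-a_iq_i}$, and $|b_ip_i-a_iq_i|/n_i$ tends to $|b_i\alpha_i-a_i\beta_i|\leq2$. The left side is thus at most $3H(z_\nu)$ for large $\nu$. Taking $T>3/c_4$ gives a contradiction.
\end{proof}

\head{Proof of Theorem \ref{fill}}
Suppose that $kM=\overline{kM}$ and that the core lengths are linearly independent over $\Q$. We shall bound $n=\max n_i$.

The $t_i$ are multiplicatively independent. All the $t_i$ and $\bar t_i$ have degree at most $2$ over $kM$, so by (\ref{degree}) they lie in a field of degree at most $Cn_1\cdots n_d$. Let $J$ be the set of $j$ for which $t_1,\dots,t_d,\bar t_j$ are multiplicatively dependent. For $j\notin J$, Theorem \ref{lehmer}(a) and Lemma \ref{height} give
$$\frac1{n_1\cdots n_d\,(\log n)^\kappa}\leq C\,h(t_1)\cdots h(t_d)h(\bar t_j)\leq\frac C{n_1\cdots n_d\,n_j},$$
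that is, $n_j\leq C(\log n)^\kappa$.

For $j\in J$ there is a relation $\bar t_j^{\,a}=\prod t_i^{b_i}$ with $a\neq0$. Taking absolute values and using the independence of the lengths, we find that $b_j=a$ and that the other $b_i$ vanish. Hence $\bar t_j/t_j$ is a root of unity.

The point $(z,\bar z)\in Y\times\overline Y$ therefore satisfies
$$x_j'=\xi_jx_j,\quad y_j'=\xi_j'y_j\quad(j\in J),\qquad x_j^{p_j}y_j^{q_j}=(x_j')^{p_j}(y_j')^{q_j}=1\quad(j\notin J),$$
for some roots of unity $\xi_j,\xi_j'$. By (ii) it is an isolated solution. B\'ezout's theorem now bounds its degree over $\Q^{ab}$ by $C\prod_{j\notin J}n_j^2\leq C(\log n)^{2d\kappa}$, and a bound of the same form holds for the degree of each $t_i$ over $\Q^{ab}$. Choose $i$ with $n_i=n$. Theorem \ref{lehmer}(b) and Lemma \ref{height} give $(\log n)^{-4d\kappa}\leq C/n$, so $n$ is bounded. \qed

\head{Remarks}
(1)\quad Volumes of Galois conjugates were used by Neumann and Yang \cite{NY} to study rationality of the Chern--Simons invariant. In their language, (\ref{vol}) says that complex conjugation negates the rational Bloch invariant of $M$. For closed $M$ this implies $\eta(M)\in\Q$, and Ramakrishnan's conjecture would give the converse. Thus Theorem \ref{main} establishes unconditionally a restriction which one could derive from $\eta(M)\in\Z$ by assuming that conjecture. As far as we know, no hyperbolic 3--manifold has been shown to have irrational $\eta$--invariant. We do not decide whether $\eta(M)\in\Z$ suffices for bounding.

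\medskip\noindent
(2)\quad We are unable to prove that only finitely many manifolds of bounded volume bound geometrically, and the alternative in Corollary \ref{bounded} reflects a real limitation of both obstructions. Take the orientation cover of a non-orientable finite volume hyperbolic 3--manifold with a single torus cusp, and fill its two cusps along slopes exchanged by the deck involution. The resulting manifolds have orientation reversing isometries. They therefore have $\eta=0$ and satisfy (\ref{vol}), and their two cores have equal length.

\medskip\noindent
(3)\quad As in \cite{LR}, orientability of $W$ is used in an essential way.

\head{Higher dimensional manifolds}
The idea for Theorem \ref{dense} is to construct hyperbolic manifolds which map, with degree prime to $3$, onto lens spaces whose fundamental groups are large cyclic $3$--groups. We then compare Chern--Simons invariants. The degree is controlled by counting the fixed circles of a finite group action, and this count reduces to class numbers.

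We start afresh with notation. Put $n=4m-1$ and $r=2m-1$, and let $q\geq9$ be a power of $3$. Write $\mu_q$ for the group of $q$th roots of unity, and set
$$\zeta=e^{2\pi i/q},\qquad K=\Q(\zeta),\qquad k=K\cap\R .$$
Then $K=k(\sqrt{-3})$, and the only finite prime of $k$ ramified in $K$ is the unique prime $\mathfrak q$ over $3$. The class numbers of $K$ and $k$ are prime to $3$ (\cite{Wa}, Theorem 10.4).

Consider the fields $E=k(\sqrt d)$ which are inert at $\mathfrak q$ and unramified over $2$, where $d>0$ and all other conjugates of $d$ are negative. Ordered by discriminant, they have relative class groups whose $3$--torsion has average size $4/3$. This is a case of \cite{BSW}, Theorem 6(a), which extends work of Datskovsky and Wright \cite{DW}. We may therefore fix such a field $E\subset\R$ with class number prime to $3$.

Let $R,R_K,R_E$ be the rings of integers of $k,K,E$ with $3$ inverted. The discriminant of $R_K/R$ is trivial, and the discriminant $\mathfrak d$ of $R_E/R$ is squarefree. Since $\mathfrak q$ splits in neither field, the unit theorem shows that the groups of elements of relative norm one are
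$$R_K^1=\mu_{2q},\qquad R_E^1=\{\pm1\}\times\langle\varepsilon\rangle,\quad\varepsilon>1 .$$

\head{Counting lattices}
For $J=K$ or $E$, a \emph{$J$--line} is an invertible $R_J$--module with a quadratic form $Q$ such that $Q(xv)=N_{J/k}(x)Q(v)$. We require that the values of $Q$ generate $R$, and that $Q$ be positive at those real places of $k$ which become complex in $J$. The automorphism group of a $J$--line is $R_J^1$.

Isomorphism classes of $J$--lines form a group $C_J$ under tensor product. The kernel of $C_J\to{\rm Pic}(R_J)$ is a subquotient of $R^\times/R^{\times2}$, so $C_J$ is finite of order prime to $3$. Writing $J=k(\sqrt\delta)$ with $\delta=-3$ or $d$, a $J$--line has a canonical bivector $(v\wedge\sqrt\delta\,v)/Q(v)$. It is independent of $v\neq0$ and has Gram determinant $-4\delta$. Gram determinants and discriminants always refer to the bilinear form $Q(x+y)-Q(x)-Q(y)$.

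A \emph{lattice} will mean a projective $R$--module $L$ of rank $4m$, with a quadratic form $Q\colon L\to R$ of discriminant ideal $\mathfrak d$, together with an element $o\in\bigwedge^{4m}V$ of Gram determinant $-4d\cdot12^r$. Here $V=L\otimes k$. We require that $V$ have signature $(n,1)$ at the identity embedding of $k$, where we denote its completion by $V_\R$, and be positive definite at the other embeddings. Isomorphisms must preserve $o$, so the automorphism group of $L$ is $\SO(L)$.

Let $F=\mu_q^r$. A \emph{marking} of $L$ is a homomorphism $\phi\colon F\to\SO(L)$ under which $V\cong k^2\oplus K^r$ as a $k[F]$--module, the action being trivial on $k^2$ and coordinatewise on $K^r$. The orthogonal sum of an $E$--line and $r$ $K$--lines is a marked lattice, with $o$ the product of the canonical bivectors.

\begin{lemma}\label{split}
This gives a bijection between $C_E\times C_K^r$ and the isomorphism classes of marked lattices. The centralizer $Z_\phi$ of a marking in $\SO(L)$ is $R_E^1\times(R_K^1)^r$.
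\end{lemma}

\begin{proof}
Since $|F|$ is invertible in $R$, a marked lattice is the orthogonal sum $L_0\perp L_1\perp\dots\perp L_r$ of its isotypic parts, $L_0$ being the fixed part. For $i\geq1$, $L_i$ is an invertible module over $R[\zeta]=R_K$. Its form is $\zeta$--invariant, hence a multiple of the norm form, and its discriminant is the square of the ideal generated by its values. As $\mathfrak d$ is squarefree, that ideal is $R$.

It follows that $L_0$ has discriminant $\mathfrak d$. Dividing $o$ by the canonical bivectors of $L_1,\dots,L_r$ leaves a bivector $o_0$ of Gram determinant $-4d$. The even Clifford algebra of $L_0$ is thus an order of discriminant $\mathfrak d$ in a field isomorphic to $E$, and so it is the maximal order. It acts on $L_0$, multiplying $Q$ by norms. Exactly one of its two identifications with $R_E$ makes $o_0$ canonical. The values of $Q$ on $L_0$ generate $R$, again because $\mathfrak d$ is squarefree. Since $L_0$ is indefinite at the identity embedding, all the positivity conditions hold.

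An isomorphism of marked lattices is $R_K$--linear on $L_i$ for $i\geq1$. It therefore preserves $o_0$, and is $R_E$--linear on $L_0$. Both assertions follow.
\end{proof}

For a subgroup $\Gamma<\SO(L)$ which is an arithmetic lattice in $\SO(V_\R)$, put
$$\nu(\Gamma)=\sum_\phi\,[Z_\phi:Z_\phi\cap\Gamma],$$
summed over the $\Gamma$--conjugacy classes of markings with image in $\Gamma$. There are finitely many classes. Each index is finite, because $Z_\phi$ preserves a lattice over the integers of $k$. Note that $\Gamma$ is cocompact, as $V$ is anisotropic. The next argument is in the spirit of Kottwitz's Euler--Poincar\'e functions \cite{Ko}.

\begin{lemma}\label{count}
There exist $L$ and $\Gamma$ with $\nu(\Gamma)$ prime to $3$.
\end{lemma}

\begin{proof}
By Lemma \ref{split}, only finitely many lattices $L$ admit a marking, up to isomorphism. For each of these, $\Lambda=\SO(L)$ acts on the barycentric subdivision $\mathcal B$ of the Bruhat--Tits building of $\SO(V\otimes k_{\mathfrak q})$. There are finitely many orbits of simplices $s$, and each stabilizer $\Lambda_s$ is an arithmetic lattice in $\SO(V_\R)$.

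The pairs $(s,\phi)$ with $\phi(F)\subset\Lambda_s$ therefore fall into finitely many $\Lambda$--orbits. Weight each orbit by $(-1)^{\dim s}[Z_\phi:Z_\phi\cap\Lambda_s]$. The index here is the size of the $Z_\phi$--orbit of $s$; in particular the fixed complex $\mathcal B^\phi$ is finite. It is also non-empty and convex, so its Euler characteristic is $1$. Summing the weights in two ways gives
$$\sum_L\ \sum_{s\bmod\Lambda}(-1)^{\dim s}\nu(\Lambda_s)=\sum_L\ \sum_{\phi\bmod\Lambda}\chi(\mathcal B^\phi)=|C_E|\,|C_K|^r .$$
The right side is prime to $3$, hence so is some $\nu(\Lambda_s)$.
\end{proof}

\head{An equivariant map to the sphere}
Fix $L$ and $\Gamma$ as in Lemma \ref{count}. The unit $\varepsilon$ is not a cube in $E$, since a cube root would lie in $R_E^1$. Hence it is not a cube in the quadratic extension $KE$. Likewise $\zeta$ is not a cube in $KE$. By Chebotarev's theorem, there are infinitely many degree one primes $\mathfrak L$ of $KE$ modulo which neither $\varepsilon$ nor $\zeta$ is a cube. Choose one whose residue characteristic $\ell>3$ is unramified in $KE$ and prime to $d$. Reduction identifies $\mu_q$ with the Sylow $3$--subgroup of $\F_\ell^\times$. Let $\pi\colon\F_\ell^\times\to\mu_q$ be the projection. Then $\pi(\varepsilon)=\zeta^j$ for an integer $j$ prime to $3$.

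From now on a bar denotes reduction modulo $\mathfrak L\cap R$. Give $\F_\ell^{4m}$ a basis $e_0,f_0,\dots,e_r,f_r$ and the form $Q(\sum x_ie_i+y_if_i)=\sum x_iy_i$. The torus $T=(\F_\ell^\times)^{r+1}$ acts by $e_i\mapsto t_ie_i$, $f_i\mapsto t_i^{-1}f_i$. Its Sylow $3$--subgroup is $P=\mu_q^{r+1}$, and we identify $F$ with the subgroup $t_0=1$ of $P$.

Given a marking $\phi$, each plane $\bar L_i$ is the sum of two isotropic eigenlines for $R_K$ or $R_E$. On just one of them the ring acts through reduction modulo $\mathfrak L$. Call an isometry $\bar L\to\F_\ell^{4m}$ \emph{adapted} to $\phi$ if, for every $i$, it takes that line to $\langle e_i\rangle$ and the other to $\langle f_i\rangle$. The adapted isometries form a free $T$--orbit $\mathcal G_\phi$.

An adapted isometry takes the $i$th canonical bivector to $-2\sqrt\delta\,e_i\wedge f_i$. It therefore takes $\bar o$ to an element $o_*$ which does not depend on $\phi$. Let $\mathcal G$ be the set of all isometries $\bar L\to\F_\ell^{4m}$ taking $\bar o$ to $o_*$. Any $g\in\mathcal G$ which carries $\bar\phi$ to the standard action of $F$ is adapted: the eigenvalues force this for $i\geq1$, and the condition on $\bar o$ then forces it for $i=0$.

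Let $\mathcal H\subset V_\R$ be the two--sheeted hyperboloid $Q=-1$, oriented by $o$. Set
$$X=\Gamma\backslash(\mathcal G\times\mathcal H),\qquad\gamma(g,x)=(g\bar\gamma^{-1},\gamma x).$$
The kernel of reduction is torsion free, so the action is free, and $X$ is a finite union of closed oriented hyperbolic $n$--manifolds. The group $P$ acts on $X$ through $\mathcal G$, by orientation preserving isometries. It also acts coordinatewise on the unit sphere $S=S^n\subset\C^{r+1}$.

\begin{lemma}\label{map}
There is a $P$--equivariant map $f\colon X\to S$ of degree prime to $3$.
\end{lemma}

\begin{proof}
If $B<P$ fixes the point $[g,x]$, then $g^{-1}Bg$ lifts uniquely to a subgroup of $\Gamma$ fixing $x$. The eigenvalues of the lifted elements lie in $\mu_q$, so they are determined by their reductions. Comparing characters gives
\begin{equation}\label{tangent}
T_x\mathcal H\oplus\R\cong V_\R\cong\C^{r+1}
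\end{equation}
as real representations of $B$. Thus every component of the fixed set $X^B$ has the same dimension as the sphere $S^B$.

For $B=F$ the lift is a marking. Writing $A_\phi=\mathcal H\cap(L_0\otimes\R)$, we obtain
$$X^F=\coprod_\phi\ (Z_\phi\cap\Gamma)\backslash(\mathcal G_\phi\times A_\phi),$$
where $\phi$ runs over the classes used to define $\nu(\Gamma)$.

Let $w=(1,\omega,\dots,\omega)\in F$, where $\omega=e^{2\pi i/3}$. The circles comprising $X^w\supset X^F$, and the circle $S^w=S^F$, have complex normal bundles on which $w$ acts as $\omega$. This orients all these circles. On $A_\phi$ the resulting orientation is the one defined by the canonical bivector of $L_0$. The quadratic plane $L_0\otimes\R$ with its $E$--action is independent of $\phi$ up to isomorphism. So the direction in which $\varepsilon$ translates $A_\phi$, relative to this orientation, is the same for all $\phi$.

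The element $-1\in R_E^1$ exchanges the two branches of $A_\phi$. Give the branches a parameter $s$ which is invariant under this element, and on which $\varepsilon$ acts by $s\mapsto s+1$. Identify $\mathcal G_\phi$ with $T$, and define
$$f(t,s)=\pi(t_0)\,e^{2\pi ijs/q}\in S^F .$$
This is $Z_\phi$--invariant and $P$--equivariant. The quotient $Z_\phi\backslash(T\times A_\phi)$ has total $s$--length $|T|/(2q)^r$. Hence $f\colon X^F\to S^F$ has degree
$$\pm\,\nu(\Gamma)\,\frac{j\,|T|}{2^rq^{r+1}},$$
which is prime to $3$.

Extend $f$ over an equivariant triangulation of $X$, one orbit of cells at a time. There is no obstruction, since a cell with stabilizer $B$ has dimension at most that of the sphere $S^B$.

On the circles of $X^w\setminus X^F$, the map $f$ is $F$--invariant. Such a circle either lies in an $F$--orbit of circles whose size is divisible by $3$, or is rotated non-trivially by $F$. In both cases the contribution to the degree is a multiple of $3$. So $f\colon X^w\to S^w$ has degree prime to $3$.

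Finally we check that $\deg f\equiv\deg(f|X^w)\pmod3$. Work in $\langle w\rangle$--equivariant cohomology with $\F_3$ coefficients, and let $y$ be the Euler class of the character $w\mapsto\omega$. Let $\vartheta$ be the class on $S$ dual to a point of $S^w$. It restricts on $S^w$ to $y^r$ times the class of a point, and every fixed circle in $X$ has normal Euler class $y^r$. The localization formula gives
$$\deg f=\int_Xf^*\vartheta=\int_{X^w}y^{-r}f^*\vartheta=\deg(f|X^w)\quad\hbox{in }\F_3 .\qedhere$$
\end{proof}

\head{Calculation of $\eta$ modulo $\Z$}
Choose an integer $D>0$ such that $D$ times the $m$th Hirzebruch $L$--polynomial is an integral polynomial $u$ in the Pontryagin classes. Substitute for these classes the elementary symmetric functions of $b_0^2,\dots,b_r^2$, and fix integers $b_i$ prime to $3$ for which the result $u(b)$ is non-zero. These choices do not depend on $q$. Put $q'=q/\gcd(q,u(b))$.

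A real vector bundle with connection whose characteristic form for $u$ vanishes has a natural class $\hat u\in H^n(\,\cdot\,;\R/\Z)$, whose Bockstein is $\pm u$ \cite{CS}. Two copies of a closed oriented Riemannian $n$--manifold $M$ bound an oriented manifold. Applying the Atiyah--Patodi--Singer formula \cite{APS} to that manifold gives
\begin{equation}\label{eta}
2D\,\eta(M)\equiv2\,\hat u(TM)[M]\pmod\Z .
\end{equation}

\begin{lemma}\label{order}
For some torsion free subgroup $\Gamma'<\Gamma\cap\SO_0(V_\R)$ of finite index, with quotient $M={\bf H}^n/\Gamma'$, the order of $2D\eta(M)$ in $\R/\Z$ is infinite or divisible by $q'$.
\end{lemma}

\begin{proof}
Let $H_\pm<P$ be generated by $(\zeta^{\pm b_0},\zeta^{b_1},\dots,\zeta^{b_r})$. These groups act freely on $S$, and hence on $X$ by Lemma \ref{map}. Let $Y$ be a product of spheres of large dimension on which $P$ acts freely, and put $X_P=(X\times Y)/P$. Smooth $H_\pm$--equivariant maps $X\to Y$ give maps $X/H_\pm\to X_P$. Consider
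$$z=[X/H_+]-[X/H_-]\in H_n(X_P;\Z).$$
Multiplying either term by $q$ gives the class of the fibre $X$, so $qz=0$.

There are two bundles with connection on $X_P$. One is $\tau$, induced by $TX$ with its Levi-Civita connection. The other is the flat real bundle $\xi$ associated with the representation $\C^{r+1}$ of $P$. The characteristic form for $u$ vanishes for both; in the case of $\tau$ it is a $4m$--form locally pulled back from $X$.

We claim that $u(\tau)-u(\xi)$ is divisible by $q$. The argument is of the kind introduced by Deligne and Sullivan \cite{DS}. Embed $K$ in $\Q_\ell$ by means of $\mathfrak L$, and embed $\Q_\ell$ in $\C$ so as to extend $K\subset\C$. The fundamental group of a component of $X_P$ consists of the sheet preserving $\gamma\in\Gamma$ with $g\bar\gamma g^{-1}\in P$, for some fixed $g\in\mathcal G$. The complexifications of $\tau\oplus\R$ and $\xi$ come from two representations of this group into $\GL(4m,\Z_\ell)$. The first is $L\otimes\Z_\ell$. The second sends $\gamma$ to the diagonal lift of $g\bar\gamma g^{-1}$ with entries in $\mu_q$. In suitable bases they have the same reduction modulo $\ell$.

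By Suslin's rigidity theorem \cite{Su}, the map of discrete stable groups $\GL(\Z_\ell)\to\GL(\F_\ell)$ induces an isomorphism on cohomology with $\Z/q$ coefficients. The Chern classes modulo $q$ of a representation over $\Z_\ell$ therefore depend only on its reduction. This proves the claim.

Now lift $\hat u(\tau)-\hat u(\xi)$ to a real cochain $c$. By the claim, its coboundary is $\delta c=qc_1+\delta c_2$ with $c_1,c_2$ integral. Represent $z$ by a cycle and write $qz=\partial e$. Then $c(z)=c_1(e)+c_2(z)\in\Z$. Hence $\hat u(\tau)(z)=\hat u(\xi)(z)$.

The lens space $S/H_+$ generates $H_n(BH_+;\Z)\cong\Z/q$. On $BH_+$ the Bockstein is an isomorphism, and $u(\xi)$ is $u(b)$ times a generator of $H^{n+1}(BH_+;\Z)$. So $a=\hat u(\xi)[S/H_+]$ has order $q'$. Conjugating the coordinate $0$ identifies $S/H_-$ with $S/H_+$, reversing orientation and preserving the flat real bundle. Using $f$, we get $\hat u(\xi)(z)=2a\deg f$. By (\ref{eta}),
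$$2D\big(\eta(X/H_+)-\eta(X/H_-)\big)\equiv4a\deg f\pmod\Z,$$
and the right side has order $q'$. Elements of finite order not divisible by the prime power $q'$ cannot sum to an element of order $q'$. Some component of $X/H_+$ or $X/H_-$ is therefore as required.
\end{proof}

To pass from large order to density we need cyclic covers. The next lemma adapts the method of Millson and Raghunathan \cite{MiR} so as to control the degree.

\begin{lemma}\label{betti}
The manifold $M$ has a finite cover $M'$ of degree prime to $3$ with $b_1(M')>0$.
\end{lemma}

\begin{proof}
A marking gives a decomposition $V=V_0\perp V_+$, where $V_0=L_0\otimes k$ and $V_+$ is totally positive definite. The plane $V_0$ determines a geodesic $A\subset{\bf H}^n$, along which $\Gamma'$ contains a translation. Choose $v\in V_0$ with $Q(v)>0$, and a $\Gamma'$--invariant lattice $L'\ni v$ over the integers of $k$.

Consider vectors $v'=v'_0+v'_+\in L'$ with $Q(v')=Q(v)$ whose orthogonal hyperplanes meet $A$. They have $Q(v_0')\geq0$, so $Q(v'_+)\leq Q(v)$ at every real place. Hence there are finitely many possibilities for $v'_+$. If $v'_+=0$ then $v'=xv$, where $x\in E$ has norm one and bounded denominator. Such $x$ lie in a finitely generated group $\Omega<E^\times$.

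Call a prime of $k$ \emph{good} if it splits in $E$ and is inert in $K$. We discard finitely many primes, so that at the remaining ones the following hold:
\begin{itemize}
\item $L'$ is unimodular and splits along $V_0\perp V_+$;
\item $2Q(v)$ and the elements of $\Omega$ are units;
\item modulo any product of distinct such primes, $\Gamma'$ contains the image of the spin group.
\end{itemize}
The last is possible by strong approximation.

Suppose that $x\in E^\times$ is not a square. By Chebotarev's theorem, $x$ and $-3$ are both non-residues at infinitely many degree one primes of $E$, and almost all of these lie over good primes. Since $\Omega/\Omega^2$ is finite, there is a product $I$ of distinct good primes such that every $x\in\Omega$ with $x\equiv1\pmod I$ is a square in $E$. Enlarge $I$ so that none of the finitely many non-zero $v'_+$ vanishes modulo $I$. Let $M'$ correspond to
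$$\Gamma''=\{\gamma\in\Gamma':\gamma v\equiv v\bmod IL'\}.$$

Modulo a good prime, of norm $N\equiv2\pmod3$, the form is the sum of a hyperbolic plane and an odd number of anisotropic planes. It therefore takes the value $Q(v)$ on exactly $N^{2m-1}(N^{2m}+1)$ vectors, and the spin group permutes these transitively. The index $[\Gamma':\Gamma'']$ is the product of these numbers over the primes dividing $I$, so it is prime to $3$.

The orbit $\Gamma''v$ defines a locally finite invariant family of co-oriented hyperplanes, and counting signed crossings gives a homomorphism $\Gamma''\to\Z$. A member of the family which meets $A$ has normal vector $xv$, with $x$ a square of norm one. This $x$ is positive, so it acts on $V_0\otimes\R$ as a translation along $A$. All crossings of $A$ thus have the same sign as that of $v^\perp$. The homomorphism is therefore non-zero on a translation along $A$.
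\end{proof}

\head{Proof of Theorem \ref{dense}}
By (\ref{eta}), $2D\eta$ is multiplied modulo $\Z$ by the degree under a finite cover. Lemmas \ref{order} and \ref{betti} then show that $\eta(M')$ has order at least $q'$ in $\R/\Z$, possibly infinite.

Choose a map $M'\to S^1$ which is onto on fundamental groups, and let $M_j$ be the associated $j$--fold cyclic cover. In the oriented bordism group $\Omega_n(S^1)=\Omega_n\oplus\Omega_{n-1}$, this map is equivalent to the union of a constant map on $M'$ and a projection $\Sigma\times S^1\to S^1$. Apply the Atiyah--Patodi--Singer formula to a bordism between them, and to its $j$--fold cover. The curvature integral is multiplied by $j$. The products $\Sigma\times S^1$ have $\eta=0$, as they have orientation reversing isometries. It follows that
$$\eta(M_j)\equiv j\,\eta(M')\pmod\Z .$$
As $j$ varies, these values come within $1/q'$ of every point of $\R/\Z$. Since $q'\to\infty$ as $q\to\infty$, the theorem follows. \qed

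\head{Proof of Theorem \ref{triality}}
Let $M$ be trialitarian, with holonomy $\rho\colon\pi_1M\to\SO_0(7,1)$. We use the following description (see \cite{BBKS}). The manifold $M$ is closed, and a finite index subgroup $\Delta<\pi_1M$ lifts to $G(k)$. Here $G$ is a simply connected group of type $D_4$ over a number field $k\subset\R$, with $G(\R)={\rm Spin}(7,1)$, and ${\rm Aut}(\C/k)$ permutes the three $8$--dimensional irreducible representations of $G$ transitively. Hence for some automorphism $\sigma$ of $\C$, the restriction of $\sigma\rho$ to $\Delta$ is isomorphic to that of a half-spin representation $S^+$.

Let $b\in H^7_c({\rm SL}(N,\C);\R)$ be the Borel class. It corresponds to the primitive generator of $H^7({\rm SU}(N);\R)$, and is compatible with increasing $N$. If $M=\partial W$, then $\sigma\rho\oplus1$ extends over $\pi_1W$, so $(\sigma\rho)^*b$ vanishes on $[M]$. Consequently $(S^+)^*b$ vanishes on $[{\bf H}^7/\Delta]$.

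However, $(S^+)^*b$ is a multiple of the volume class, and the multiple can be read off from the induced map of compact duals
$$S^7={\rm Spin}(8)/{\rm Spin}(7)\to{\rm SU}(8).$$
Let $e$ be the unit vector fixed by ${\rm Spin}(7)$, viewed in the Clifford algebra. The Cartan involution is conjugation by $e$, so this map is $g\mapsto S^+(geg^{-1}e^{-1})$. It sends $v\in S^7$ to Clifford multiplication by $ve^{-1}$, and hence generates $\pi_7({\rm SU}(8))\cong\Z$ by \cite{ABS}. The primitive class is non-zero on this generator. So $(S^+)^*b$ is a non-zero multiple of the volume class, a contradiction. \qed

\end{document}
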